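\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Regularity of $C^1$ CR-mappings of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a CR-transversal CR-map of class $C^1$ between holomorphically nondegenerate real-analytic hypersurfaces in $\C^n$ and $\C^{n+1}$ is real-analytic on a dense open set. This settles the real-analytic case of a conjecture of Kossovskiy, Lamel and Xiao, with initial regularity $C^1$ in every dimension. The smooth case also holds for $C^1$ maps, provided the target is nondegenerate at image points; without this proviso it is false. We obtain regularity everywhere, in any codimension, when the Levi ranks agree. As an application, proper holomorphic maps $\mathbb B^n\to\mathbb B^{n+1}$ which are $C^1$ up to the boundary are rational.
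\end{abstract}
\maketitle

\section{Introduction}

The reflection principle asks when a CR-map with a few derivatives inherits the regularity of its source and target. Its study in several variables goes back to Fefferman, Lewy and Pinchuk; see \cite{BER} for the equidimensional theory. In positive codimension some initial regularity is indispensable: Dor \cite{Do} found proper holomorphic maps $\mathbb B^n\to\mathbb B^{n+1}$ which are continuous on the closed ball and are not $C^2$ up to any open piece of the sphere.

In codimension one the standard hypothesis has been $C^2$. Under it, Cima and Suffridge \cite{CS1} treated spheres, Huang \cite{Hu} treated real-analytic strongly pseudoconvex hypersurfaces, and Berhanu and Xiao \cite{BX1,BX2} treated smooth Levi-nondegenerate ones. Kossovskiy, Lamel and Xiao \cite{KLX} allowed the target to be Levi-degenerate. For CR-transversal $C^2$ maps from a strongly pseudoconvex source, they proved regularity everywhere if the target is uniformly $2$-nondegenerate, and on a dense open set if it is finitely or holomorphically nondegenerate. They conjectured that the second conclusion holds whenever both hypersurfaces are finitely nondegenerate on dense open subsets and the map is of class $C^{k}$, for some $k=k(n)$.

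Related results in higher codimension are due to Mir \cite{M}, Lamel and Mir \cite{LM}, Xiao \cite{X}, and Greilhuber and Lamel \cite{GL}. In particular, \cite{X} gives regularity everywhere for $C^2$ maps from a strongly pseudoconvex source to a $2$-nondegenerate target of the same constant Levi rank. The paper \cite{GL} admits Levi-degenerate sources, for maps of class at least $C^2$ into certain pseudoconvex targets of constant Levi rank.

Here we resolve the conjecture, with $k=1$. This is the least integer for which CR-transversality is defined. Throughout, $n\ge2$, and \emph{regular} means $C^\infty$ in the smooth category and real-analytic in the real-analytic one. Our first result is about regularity at every point.

\begin{theorem}\label{T1}
Let $M\subset\C^n$ and $M'\subset\C^N$ be regular hypersurfaces. Suppose that $M'$ is finitely nondegenerate with Levi form of constant rank $r\geq1$, and that the Levi form of $M$ has rank $r$. Then every CR-transversal CR-map $F:M\to M'$ of class $C^1$ is regular everywhere.
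\end{theorem}

If $M$ is strongly pseudoconvex and $M'\subset\C^{n+1}$ is uniformly $2$-nondegenerate, both Levi ranks equal $n-1$ near the image. Thus Theorem~\ref{T1} contains \cite[Theorem 1]{KLX}. The initial regularity does not depend on the order of nondegeneracy, in contrast with Lamel's theorems \cite{L1,L2}, which require class $C^k$ for $k$-nondegenerate maps. Our main result is the following.

\begin{theorem}\label{T2}
Let $M\subset\C^n$ and $M'\subset\C^{n+1}$ be regular hypersurfaces, and let $F:M\to M'$ be a CR-transversal CR-map of class $C^1$. Suppose that $M$ is finitely nondegenerate on a dense subset and that one of the following holds:
\begin{itemize}
\item[(i)] $M'$ is real-analytic and holomorphically nondegenerate;
\item[(ii)] $M'$ is finitely nondegenerate at $F(p)$ for a dense set of $p\in M$.
\end{itemize}
Then $F$ is regular on a dense open subset of $M$.
\end{theorem}

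To my knowledge this is new even for spheres, where it has the following consequence.

\begin{corollary}\label{C}
A proper holomorphic map $\mathbb B^n\to\mathbb B^{n+1}$ which extends $C^1$ to a nonempty open piece of the sphere is rational. Up to automorphisms it is $Z\mapsto(Z,0)$ if $n\ge3$, and one of Faran's four maps if $n=2$.
\end{corollary}

In the next examples $S$ is a small piece of $\{\im w=|z|^2\}$, and $f$ is a nowhere smooth CR function on $S$ of class $C^k$. Such functions exist for every $k$ \cite[Theorem 2.7]{BX1}. The first example shows that the smooth conjecture is false if read literally, so that nondegeneracy has to be imposed at image points as in (ii).

\begin{example}
Consider the Fr\'echet space of real smooth functions $\chi(z,\re w,t)$ which are flat along the graph of $t=f$. Put $M'_\chi=\{\im w=|z|^2+\chi\}$. Over a given point off the graph, $M'_\chi$ is Levi-nondegenerate for an open dense set of $\chi$, because the $2$-jet of $\chi$ there is arbitrary. By Baire's theorem, some $M'_\chi$ is Levi-nondegenerate on a dense open set. The map $(z,w,f):S\to M'_\chi$ is CR-transversal, of class $C^k$, and nowhere smooth.
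\end{example}

\begin{example}
Let $Q=\{\im w=|z|^2+|t_1|^2-|t_2|^2\}$. The map $(z,w,f,f):S\to Q$ shows that Theorem~\ref{T2} fails in codimension two. Regarded as a map on $S\times\C$, it shows that the hypothesis on $M$ cannot be dropped. The map $(0,0,f,f)$ does the same for transversality. Finally, by \cite[Example 1.2]{KLX}, regularity may fail at some points.
\end{example}

The general reflection scheme is that of Webster \cite{W1}, in the almost holomorphic form of \cite{NWY,L2}. The idea of drawing an extra equation from the degeneracy locus of the target comes from \cite{KLX}. The division into two cases in Section 6 is modelled on the $C^2$ arguments of \cite{Hu,BX2}. What replaces the missing second derivative is a quadratic estimate for the holomorphic extension of $F$, proved with a pseudoanalytic continuation in the sense of Dyn'kin \cite{Dy}.

Section 2 collects definitions and interior estimates, and Section 3 sets up the reflection argument. Theorem~\ref{T1} is proved in Section 4. Sections 5 and 6 prepare the proof of Theorem~\ref{T2}, which is given in Section 7.

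\section{Preliminaries}

We work locally and shrink neighborhoods without comment. Let $\rho(Z)$ and $\rho'(W)$ be defining functions of $M$ and $M'$. The fibers of $H=T^{1,0}M$ and $H'=T^{1,0}M'$ are regarded as subspaces of $\C^n$ and $\C^N$, and vector fields act on vectors componentwise. The Levi forms are
\[
\mathcal L(A,\bar B)=(\bar B\rho_Z)\cdot A,\qquad \mathcal L'(A,\bar B)=(\bar B\rho'_W)\cdot A .
\]
The hypersurface $M$ is \emph{finitely nondegenerate} at $p$ if $\rho_Z$ and its iterated derivatives along sections of $\bar H$ span $\C^n$ at $p$. This is an open condition. A real-analytic hypersurface is \emph{holomorphically nondegenerate} if and only if it is finitely nondegenerate off a nowhere dense real-analytic subset \cite{BER}.

For a $C^1$ CR-map we have $dF=\partial F\,dZ$ on $M$, where $\partial F$ is a matrix of continuous CR functions. Moreover $\rho'_W(F)\,\partial F=\lambda\rho_Z$ with $\lambda$ real and continuous, and $F$ is \emph{CR-transversal} if $\lambda$ has no zeros. Applying $\bar B$ to $\rho'_W(F)\,\partial F\,A=0$, for smooth sections $A,B$ of $H$, gives
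\begin{equation}\label{levi}
\mathcal L'(\partial F\,A,\overline{\partial F\,B})=\lambda\,\mathcal L(A,\bar B).
\end{equation}

\begin{lemma}\label{nofield}
If $M$ is finitely nondegenerate, every continuous section of $H$ with CR components is zero. If in addition $F$ is CR-transversal, $\partial F$ is injective on a dense open set.
\end{lemma}

\begin{proof}
For the first statement, differentiate $\rho_Z\cdot A=0$ repeatedly along $\bar H$, in the sense of distributions. If $\partial F$ had constant rank $<n$ on an open set, Cramer's rule would give a nonzero continuous CR vector $A$ with $\partial F\,A=0$. Then $\lambda\rho_Z\cdot A=0$, a contradiction.
\end{proof}

Assume from now on that $\mathcal L\neq0$. We use Lewy's extension theorem \cite{Bo}. In suitable affine coordinates $Z=(z,w)$ we have $M=\{\delta=0\}$, where $\delta=\im w-\varphi(z,\re w)$, and continuous CR functions extend holomorphically and continuously to a one-sided neighborhood $\Omega\subset\{\delta>0\}$. The extension of $F$ is $C^1$ up to $M$. If $\mathcal L$ has eigenvalues of both signs, CR functions extend to a full neighborhood.

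Let $L_j=\partial_{z_j}+\ell_j\partial_w$, $1\le j\le n-1$, be the standard basis of $H$. We extend $\ell_j$ smoothly off $M$ so that $\partial_{\bar w}\ell_j$ is flat on $M$. Then $L_j\delta=O(\delta)$. Give $L_j,\bar L_j$ the weight $1/2$ and $\partial_w,\partial_{\bar w}$ the weight $1$. A \emph{word} is a product of these fields, and its weight is the sum of their weights. For $Z\in\Omega$, $t\geq0$ and $h=\delta(Z)+t$, put
\[
\Delta_t(Z)=\Big\{(z',w'):\ |z'-z|<c\sqrt h,\ \big|w'-w-it-\textstyle\sum_j\ell_j(Z)(z'_j-z_j)\big|<ch\Big\}.
\]
This set is centered at $Z+ite_n$. We fix $c$ so small that $h/2\le\delta\le 2h$ on it. Finally, let
\[
\mu=\delta\,|F_{ww}| .
\]

\begin{lemma}\label{interior}
The function $\mu$ tends to $0$ uniformly as $\delta\to0$. For a word $\Pi$ of weight $m$ and a fixed small $t_0$,
\begin{equation}\label{word}
|\Pi F(Z)|\le C+C\int_0^{t_0}(\delta(Z)+t)^{-m}\sup_{\Delta_t(Z)}\mu\;dt .
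\end{equation}
In particular, $\Pi F=O(\log(1/\delta))$ if $m=1$, and $\Pi F=O(\delta^{1-m})$ if $m>1$. Hence $L_jF$ is H\"older continuous of exponent $1/2$ up to $M$.
\end{lemma}

\begin{proof}
The first statement follows from Cauchy's estimate and the uniform continuity of $F_w$. Next, Taylor's formula gives
\[
F(Z)=F(Z+it_0e_n)-it_0F_w(Z+it_0e_n)-\int_0^{t_0}t\,F_{ww}(Z+ite_n)\,dt .
\]
Rescale $\Delta_t(Z)-ite_n$ affinely to unit size. The coefficients of $\sqrt h\,L_j$ and $h\,\partial_w$ are then uniformly bounded together with all their derivatives. By Cauchy's estimates, $\Pi$ applied to $F_{ww}(\cdot+ite_n)$ is at most $Ch^{-m-1}\sup_{\Delta_t(Z)}\mu$ at $Z$. This gives \eqref{word}. The last statement follows from $|\nabla L_jF|\le C\delta^{-1/2}$.
\end{proof}

\section{Reflection}

Let $x=(x',s)$ be coordinates on $\R^{2n-1}$, and write $\zeta=s+i\tau$. We define a class $\A$ of germs of functions of $x$ at a point $p$.

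In the real-analytic category, $u\in\A$ if $u$ is the continuous boundary value of a holomorphic function on a local wedge $\{|\im x'|<c\,\im s\}$. In the smooth category, $u\in\A$ if $u$ has a continuous extension $\hat u(x,\tau)$ to $\tau\ge0$, smooth for $\tau>0$, such that for some $\alpha\in(0,1)$
\begin{equation}\label{classA}
|\partial^\beta\hat u|\le C_\beta\,\tau^{\alpha-|\beta|}\quad(|\beta|\ge1),\qquad \partial_{\bar\zeta}\hat u=O(\tau^\infty).
\end{equation}
Such a $\hat u$ is H\"older continuous. We write $u\in\A_p$ if the last condition is weakened to $\tau\,\partial_{\bar\zeta}\hat u=O((|x-p|+\tau)^\infty)$. In the real-analytic category we set $\A_p=\A$.

Let $\gamma(x)$ be a regular parametrization of $M$ such that $i\partial_s\gamma$ points into $\Omega$. We use it to regard functions on $M$ as functions of $x$.

\begin{lemma}\label{examples}
Regular functions, H\"older continuous CR functions, and the components of $L_jF$ belong to $\A$.
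\end{lemma}

\begin{proof}
In the real-analytic category, complexify $\gamma$ and $\ell_j\circ\gamma$. In the smooth category, extend them almost holomorphically in $s$ to $\hat\gamma$ and $\hat\ell_j$, so that $\delta\circ\hat\gamma\asymp\tau$.

The extension to $\Omega$ of an $\alpha$-H\"older CR function $u$ satisfies $u_w=O(\delta^{\alpha-1})$, by the Hardy--Littlewood theorem on the lines $z=\mathrm{const}$. Cauchy's estimates and integration in the direction $ie_n$ give $\nabla^k u=O(\delta^{\alpha-k})$. So $u\circ\hat\gamma$ satisfies \eqref{classA}.

For $L_jF$ we take $F_{z_j}\circ\hat\gamma+\hat\ell_j\,F_w\circ\hat\gamma$. This differs from $(L_jF)\circ\hat\gamma$ by $F_w\circ\hat\gamma$ times a smooth function vanishing for $\tau=0$. By Lemma~\ref{interior} it satisfies \eqref{classA} with $\alpha=1/2$.
\end{proof}

\begin{lemma}\label{implicit}
Let $v\in\A$ and let $u$ be continuous, both vector valued. Suppose that $R(u,v)=0$, where $R$ is regular and $R_u$ is invertible at $(u(p),v(p))$. If $\bar\partial R$ is flat at $(u(p),v(p))$, then $u\in\A_p$. If it is flat at every point $(u(x),v(x))$, then $u\in\A$.
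\end{lemma}

\begin{proof}
The real implicit function theorem gives $u=\Theta(v)$ with $\Theta$ regular. Differentiating $R(\Theta(v),v)=0$ shows that $|\bar\partial\Theta|\le C|\bar\partial R|$. In the real-analytic category $\Theta$ is therefore holomorphic. In the smooth category, $\hat u=\Theta(\hat v)$ has the required properties because $\hat v$ is H\"older continuous.
\end{proof}

We write $O(\infty)$ for $O(|x-p|^\infty)$, and say that $u$ \emph{has an expansion at $p$} if $u=f+O(\infty)$ with $f$ smooth. By the converse of Taylor's theorem, a function that has expansions at all points, with locally uniform bounds, is smooth.

\begin{lemma}\label{edge}
If $u,\bar u\in\A$, then $u$ is regular. If $u,\bar u\in\A_p$, then $u$ has an expansion at $p$, with bounds depending only on those in the definition of $\A_p$.
\end{lemma}

\begin{proof}
The real-analytic case is the edge-of-the-wedge theorem. In the smooth case it suffices to prove the second statement. Let $p=0$, and continue $\hat u$ to $\tau<0$ by conjugating the extension of $\bar u$. Choose $\psi\in C^\infty_0(\C)$ equal to $1$ near $0$, with $\partial_{\bar\zeta}\psi$ flat on $\R$. For small $\epsilon$ and $|x|\le\epsilon^2$,
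\[
u(x)=\frac1\pi\iint\frac{h(x',\zeta)}{s-\zeta}\,dA(\zeta),\qquad h=\partial_{\bar\zeta}\big[\psi(\zeta/\epsilon)\,\hat u\big].
\]
Fix an odd integer $m$. Using a cutoff in $\tau$, write $h=h_1+h_2$, with $h_1$ supported in $|\tau|\ge\epsilon^k$ and $h_2$ in $|\tau|\le2\epsilon^k$. Since $|h|\le C(|\tau|^{\alpha-1}+\epsilon^{-1})$, the contribution of $h_2$ is $O(\epsilon^m)$ if $k$ is large.

On the support of $h_1$ we have $\partial_{\bar\zeta}\hat u=O(\epsilon^\infty)$. By interpolation with the first bound in \eqref{classA}, the same holds for its derivatives. The flatness of $\partial_{\bar\zeta}\psi$ absorbs the negative powers of $\tau$ in the remaining term of $h_1$. Thus $|\partial_x^\beta h_1|\le C\epsilon^{-1-|\beta|}$, and the contribution $u_1$ of $h_1$ satisfies $|\partial^\beta u_1|\le C\epsilon^{-|\beta|}$.

It follows that on $|x|\le\epsilon^2$ the function $u$ is within $C\epsilon^m$ of a polynomial of degree $<m$. The coefficients of degree $j$ of the polynomials for $\epsilon$ and $\epsilon/2$ differ by $O(\epsilon^{m-2j})$. Summing over dyadic $\epsilon$ gives a polynomial $Q_m$ with $u=Q_m+O(|x|^{m/2})$. Borel's lemma completes the proof.
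\end{proof}

By a \emph{relation} we mean a polynomial $R(W,v)$ in $v$ whose coefficients are regular functions of $W\in M'$. Vectors tangent to $M'$ act on it with $v$ fixed.

\begin{proposition}\label{reflect}
Let $G,v\in\A$, where $G$ takes values in $M'$, and let $R_i$ be relations with $R_i(G,v)=0$. If no nonzero vector in $\bar H'_{G(p)}$ annihilates all $R_i(\cdot,v(p))$, then $G$ is regular near $p$.
\end{proposition}

\begin{proof}
Select $N-1$ relations whose differentials are independent on $\bar H'$. Extend $\rho'$ and their coefficients to functions of $(W,\chi)\in\C^{2N}$, almost holomorphic (resp.\ holomorphic) along $\chi=\bar W$. The system $\rho'(G,\chi)=0$, $R_i(G,\chi,v)=0$ is solved by $\chi=\bar G$, and its Jacobian in $\chi$ is invertible. So $\bar G\in\A$ by Lemma~\ref{implicit}, and Lemma~\ref{edge} applies.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We prove a stronger statement, which will be needed in Section 7.

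\begin{proposition}\label{equal}
Let $F:M\to M'\subset\C^N$ be a CR-transversal CR-map of class $C^1$ between regular hypersurfaces. Suppose that $\mathcal L$ has rank $r\ge1$ at $p_0$, that the minors of order $r+1$ of $\mathcal L'$ are flat at every point of $F(M)$, and that $M'$ is finitely nondegenerate at $F(p_0)$. Then $F$ is regular near $p_0$.
\end{proposition}

\begin{proof}
Let $p$ be near $p_0$ and $q=F(p)$. We show that $F$ has an expansion at $p$, uniformly in $p$. In the real-analytic category, flat functions and $O(\infty)$ errors vanish identically and all functions produced are real-analytic, so the same argument gives analyticity.

\medskip\noindent\textbf{Step 1: coordinates.}
By \eqref{levi}, $\mathcal L'$ has rank $r$ along $F(M)$. Choose a regular rank $r$ subbundle of $H'$ on which $\mathcal L'$ is nondegenerate, and let $K'$ be its Levi-orthogonal complement, of rank $e=N-1-r$. Then $\mathcal L'(K',\cdot)$ is flat at $q$. After renumbering, $L_1F,\dots,L_rF$ span $H'/K'$.

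Choose a linear map $W^*:\C^N\to\C^e$ injective on $K'$, and the frame $K_a$ of $K'$ with $K_aW^*_b=\delta_{ab}$. Up to terms flat at $q$, the sections of $K'\oplus\bar K'$ are exactly those sections of $H'\oplus\bar H'$ whose brackets preserve $H'\oplus\bar H'$. By the Jacobi identity, the brackets of the fields $K_a,\bar K_b$ lie in $K'\oplus\bar K'$ up to flat terms. They also annihilate $W^*$ and $\bar W^*$, so they are flat at $q$.

Parametrize the slice $M'\cap\{W^*=W^*(q)\}$ by $y\in\R^{2r+1}$, regularly in $q$ and with $q$ at the origin. Let $\gamma'(y,t)$ be the image of the point $y$ under the time one flow of $\sum_a(t_aK_a+\bar t_a\bar K_a)$. Then $(y,t)$ are coordinates on $M'$, we have $t=W^*-W^*(q)$, and $\partial_{t_a}-K_a$ is flat at $q$.

Assuming $\rho'_{w_N}\ne0$, put $\vartheta=\rho'_W/\rho'_{w_N}$. For $A,B\in H'$ we have $(\bar B\vartheta)\cdot A=\mathcal L'(A,\bar B)/\rho'_{w_N}$, and the last component of $\vartheta$ is constant. Therefore
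\begin{equation}\label{flat}
\partial_{\bar t}\gamma'\ \text{ and }\ \partial_{\bar t}\vartheta\ \text{ are flat at }(y,t)=0 .
\end{equation}

\medskip\noindent\textbf{Step 2: $y\circ F$ has an expansion.}
Extend $\gamma'$ and $\vartheta$ almost holomorphically (resp.\ holomorphically) in $y$. The function $(y,t)\circ F$ solves
\[
\gamma'(y,t)=F,\qquad \vartheta(y,t)\cdot L_jF=0\quad(1\le j\le r).
\]
These are $N+r$ equations for $N+r$ complex unknowns. An element of the kernel of their Jacobian at $0$ is a complex tangent vector $\xi$ in the span of $\partial_y$ and $\partial_t$. The first equation gives $\xi\in\bar H'$. The others then give $\xi\in\bar K'$, which is spanned by $\partial_{\bar t}$. So $\xi=0$.

By \eqref{flat} and Lemmas~\ref{examples} and~\ref{implicit}, $y\circ F\in\A_p$. Since this function is real, Lemma~\ref{edge} gives
\[
y\circ F=f+O(\infty)
\]
with $f$ regular and real. The bounds are uniform in $p$. The Taylor coefficients of $f$ at $p$ are uniform limits of difference quotients of $y\circ F$, so they depend continuously on $p$.

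\medskip\noindent\textbf{Step 3: equations for $g=t\circ F$.}
The function $g$ is CR and of class $C^1$. Put $\Psi(x,t)=\gamma'(f(x),t)$, so that $\Psi(x,g(x))-F(x)=O(\infty)$. With $\bar L_j$ acting on $x$, we claim that
\begin{equation}\label{rel}
(\bar L^\alpha\Psi)(x,g(x))=O(\infty)\qquad(|\alpha|\ge1).
\end{equation}
Suppose that $h=O(\infty)$ and $\bar L_jh=h_1+O(\infty)$, with $h_1$ Lipschitz. Testing against bump functions on balls of radius $|x-p|^m$ about $x$ shows that $h_1=O(\infty)$. As $\bar L_jF=0$, $\bar L_jg=0$, and $\Psi_{\bar t}$ is flat at $(p,0)$, this proves \eqref{rel} by induction.

\medskip\noindent\textbf{Step 4: the matrices $\bar L^\alpha\Psi_t(p,0)$, $|\alpha|\geq 1$, have no common kernel.}
Let $b\in\C^e$ lie in all the kernels. Put $G(x)=\Psi(x,0)$ and $V(x)=\Psi_t(x,0)b$. Let $\mathfrak q$ be the ideal of formal series $h$ at $p\in M$ such that $\bar L^\alpha h(p)=0$ for all $\alpha$. It is generated by $Z-Z(p)$, and the quotient is a power series ring in $\bar z-\bar z(p)$.

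The components of $G-q$ lie in $\mathfrak q$ by \eqref{rel}, and those of $V-V(p)$ do by the choice of $b$. Also $\vartheta(G)\cdot V$ is flat at $p$, because $\partial_{t_a}-K_a$ is flat at $q$. So the function $\phi=\vartheta\cdot V(p)$ on $M'$ satisfies $\phi\circ G\in\mathfrak q$.

Let $I\subset\C[[y]]$ be the ideal generated by $\gamma'(y,0)-q$. The slice is a real hypersurface in $\C^{r+1}$. Hence $I$ defines a formal complex manifold of dimension $r$, whose tangent space is identified with $\bar H'_q/\bar K'_q$. Composition with $f$ induces a homomorphism
\[
\C[[y]]/I\longrightarrow\C[[x-p]]/\mathfrak q .
\]
Its tangent map is the map $\bar H_p\to\bar H'_q/\bar K'_q$ induced by $dF$, which is onto. So the homomorphism is the pull-back by a formal submersion, and is injective. It follows that $\phi(y,0)\in I$.

By \eqref{flat}, the Taylor series of $\phi$ does not involve $\bar t$. It therefore lies in the ideal generated by $W-q$, and all iterated derivatives of $\phi$ along $\bar H'$ vanish at $q$. Finite nondegeneracy gives $V(p)=0$, and so $b=W^*(V(p))=0$.

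\medskip
We can now select $e$ scalar equations $\Theta(x,g)=O(\infty)$ from \eqref{rel} with $\Theta_t(p,0)$ invertible. Note that $\Theta_{\bar t}(p,0)=0$. By the continuity observed in Step 2, the selection made for $p_0$ serves for all nearby $p$. The implicit function theorem shows that $g$, and hence $F$, has an expansion at $p$, uniformly in $p$.
\end{proof}

Theorem~\ref{T1} is the case in which the minors vanish identically.\qed

\section{Regularity of the image}

In this section $N=n+1$, and $F$ is a CR-transversal CR-map of class $C^1$ with $\partial F$ injective. We assume that $M$ is finitely nondegenerate and that $\mathcal L$ has constant rank $r\geq1$. Its kernel $K$ has rank $\kappa=n-1-r$. Put
\[
X=F(M),\qquad P=\partial F(H),\qquad P_0=\partial F(K),
\]
and let $P^\perp\subset H'$ be the Levi-orthogonal complement of $P$. Then $X$ is a $C^1$ submanifold of $M'$ transversal to $\re H'$, and $TX\cap\re H'=\re P$. The space $P=\partial F(\C^n)\cap H'$ is a hyperplane in $H'$. By \eqref{levi}, $P\cap P^\perp=P_0$. We fix a linear map $W^\#:\C^{n+1}\to\C^\kappa$ which is injective on $P_0$.

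\begin{lemma}\label{image}
If $X$ is a regular submanifold, then $F$ is regular.
\end{lemma}

\begin{proof}
Choose a linear map $\pi:\C^{n+1}\to\C^n$ injective on $\partial F(\C^n)$. Then $\pi\circ F$ is a $C^1$ CR-diffeomorphism onto the regular hypersurface $\pi(X)$, which has Levi rank $r$ by \eqref{levi}. By Theorem~\ref{T1}, its inverse is regular. Hence so are $\pi\circ F$ and $F=(\pi|_X)^{-1}\circ\pi\circ F$.
\end{proof}

We give two criteria for the regularity of $X$. Write $\Lambda=(L_1F,\dots,L_{n-1}F)$.

\begin{lemma}\label{transverse}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $P^\perp=P_0$ at $p$;
\item[(b)] there is a relation $R$ with $R(F,\Lambda)=0$ such that the vectors in $\bar H'_{F(p)}$ annihilating $R(\cdot,\Lambda(p))$ are exactly those in $\bar P$.
\end{itemize}
Then $X$ is regular near $F(p)$.
\end{lemma}

\begin{proof}
The distribution $\re K$ is tangent to a regular foliation by complex manifolds \cite{Fre}. So we may parametrize $M$ by $\gamma(y,\xi)$, holomorphic in $\xi\in\C^\kappa$, with $s$ one of the real variables $y$. The functions $\ell_j\circ\gamma$ are also holomorphic in $\xi$, since $\bar B\rho_Z$ is proportional to $\rho_Z$ for $B\in K$. The extensions $\hat F,\hat\Lambda$ in Lemma~\ref{examples} can therefore be taken holomorphic in $\xi$.

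Solve $W^\#(\hat F)=c$ for $\xi=\hat\xi(y,\tau,c)$. From the corresponding properties of $\hat F$ we get $|\partial^\beta\hat\xi|\le C\tau^{1-|\beta|}$ for $|\beta|\geq1$, and $\partial_{\bar\zeta}\hat\xi=O(\tau^\infty)$. In the real-analytic category, $\hat\xi$ is holomorphic in $c$ and in the complexified $y$ on a wedge.

Let $\varsigma(y,c)=(y,\hat\xi(y,0,c))$, a local $C^1$ diffeomorphism. Substituting $\hat\xi$ into $\hat F$ and $\hat\Lambda$ shows that $G=F\circ\varsigma$ and $v=\Lambda\circ\varsigma$ belong to $\A$ as functions of $(y,c)$. So does $\bar c$. They satisfy
\[
\rho'_W(G)\cdot v_j=0,\qquad \overline{W^\#(G)}-\bar c=0,
\]
and in case (b) also $R(G,v)=0$. If $\bar B\in\bar H'$ annihilates these relations, then $B\in P^\perp$ and $W^\#(B)=0$, and in case (b) also $B\in P$. In both cases $B\in P_0$, and so $B=0$. By Proposition~\ref{reflect}, the immersion $G$ is regular. Its image is $X$.
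\end{proof}

\begin{lemma}\label{tangent}
Suppose that a regular section $A$ of $H'$ takes values in $P$ along $X$, and that $\mathcal L'(A,\bar A)\neq0$ at $q\in X$. Then $X$ is regular near $q$.
\end{lemma}

\begin{proof}
The fields $\re A$ and $\im A$ are tangent to $X$. Their flows preserve $X$, by Peano's theorem on $X$ and uniqueness on $M'$. Hence their bracket $T$ is also tangent to $X$. It is transversal to $\re H'$.

Let $\Sigma\subset M'$ be a regular hypersurface through $q$ transversal to $T$. Projection along $T$ identifies $T\Sigma$ with $\re H'$, and so defines a regular almost complex structure on $\Sigma$. It takes $T(X\cap\Sigma)$ onto $\re P$. Thus $X\cap\Sigma$ is an almost complex submanifold of class $C^1$.

In suitable coordinates this submanifold is the graph of a function $g:\C^{n-1}\to\C$ with $g(0)=0$, satisfying $\bar\partial g=\Phi(z,g,dg)$, where $\Phi$ is regular and $\Phi(0,0,\cdot)=0$. The $L^k$ estimates for $\bar\partial$, applied to difference quotients, give $g\in W^{2,k}$ near $0$ for large $k$. Applying the divergence to the equation gives a second order elliptic system. By Schauder theory and Morrey's analyticity theorem \cite[Chapter 6]{Mo}, $g$ is regular. Finally, $X$ is swept out from $X\cap\Sigma$ by the flow of $T$.
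\end{proof}

\section{The Levi-nondegenerate case}

\begin{proposition}\label{nondeg}
Let $M\subset\C^n$ and $M'\subset\C^{n+1}$ be regular Levi-nondegenerate hypersurfaces. Every CR-transversal CR-map $F:M\to M'$ of class $C^1$ is regular on some nonempty open set.
\end{proposition}

Here $H'=P\oplus P^\perp$, and $P^\perp$ is a line. Put $\theta=\rho'_W(F)$ on $\Omega$. The $n$ rows
\begin{equation}\label{rows}
\theta,\ \bar L_1\theta,\ \dots,\ \bar L_{n-1}\theta
\end{equation}
are $1/2$-H\"older up to $M$, where their common kernel is $P^\perp$. Near $M$ their common kernel is therefore spanned by a vector $V$ with one component equal to $1$. It is a smooth function of $F$ and the $L_jF$. On $\Omega$ define
\[
\omega_{jk}=(\bar L_j\bar L_k\theta)\cdot V .
\]

\medskip\noindent\textbf{Case I: all $\omega_{jk}$ tend to $0$ at every point of $M$.}
We have $\theta\cdot\bar L_jV=0$ and $\bar L_k\theta\cdot\bar L_jV=-\omega_{jk}$, and one component of $\bar L_jV$ is zero. Hence $\bar L_jV\to0$ locally uniformly.

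Write $V$ as a function of $x\in M$ and $\delta$. The field $\bar L_j$ differs from its restriction to $M$ by a field of size $O(\delta)$, while $\nabla V=O(\delta^{-1/2})$. So $V|_M$ is CR. Being H\"older continuous, it belongs to $\A$. Now Proposition~\ref{reflect} applies to the relations
\[
\rho'_W(F)\cdot L_jF=0,\qquad \rho'_W(F)\cdot V=0,
\]
because $\mathcal L'$ is nondegenerate and the $L_jF$ together with $V$ span $H'$.

\medskip\noindent\textbf{Case II: there are $\omega=\omega_{jk}$, $c_0>0$ and points $Z_\nu\to p\in M$ with $|\omega(Z_\nu)|\ge3c_0$.}
We work near $p$, and until the last paragraph in the smooth category. Measure tangent vectors to $\Omega$ by
\[
\|\xi\|=\delta^{-1/2}|\xi|+2\delta^{-1}|\partial\delta(\xi)|,
\]
and let $\dist$ be the associated path distance. The following facts are immediate.
\begin{itemize}
\item[(1)] The function $\log\delta$ is $1$-Lipschitz. A path of length $l$ starting at $Z$ has Euclidean length at most $l\,(\delta(Z)e^l)^{1/2}$.
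\item[(2)] A unit vector has components $O(\delta^{1/2})$ along $L_j,\bar L_j$ and $O(\delta)$ along $\partial_w,\partial_{\bar w}$.
\item[(3)] The set $\Delta_t(Z)$ lies within distance $C+C\log(1+t/\delta(Z))$ of $Z$.
\item[(4)] Parametrize a line $z=z_0$ by $Z(\zeta)=(z_0,\zeta+i\hat\varphi(z_0,\zeta))$, where $\hat\varphi$ is an almost holomorphic extension of $\varphi$ in $s$. Then $Z(\zeta_0)$ and $Z(\zeta)$ are joined by a path of length at most $C\log E$, where $E=|\bar\zeta-\zeta_0|^2/(\tau\tau_0)\geq4$. The path goes up to height $|\bar\zeta-\zeta_0|$, across, and down.
\end{itemize}
Fix $\sigma\in(0,1/8)$ with $C\sigma\le1/8$ for the constants in (3) and (4), and put
\[
\mu^*(Z)=\max\Big\{\delta(Z)^\sigma,\ \sup_{Z'\in\Omega}e^{-\sigma\dist(Z,Z')}\mu(Z')\Big\}.
\]
Then $\mu^*(Z')\le e^{\sigma\dist(Z,Z')}\mu^*(Z)$, and $\mu^*\to0$ uniformly as $\delta\to0$. By (3) and \eqref{word},
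\begin{equation}\label{word2}
|\Pi F|\le C\delta^{1-m}\mu^*\qquad\text{for words of weight }m\ge3/2 .
\end{equation}
The row $\bar L_j\bar L_k\theta$ is affine in $\overline{L_jL_kF}$, with coefficients smooth in $F$ and $\Lambda$. So it is $O(\log(1/\delta))$. By (2), Lemma~\ref{interior} and \eqref{word2}, every unit vector $\xi$ satisfies
\begin{equation}\label{grad}
|\xi(\bar L_j\bar L_k\theta)|+|\xi\omega|\le C\mu^*+C\delta^{1/2}\log^2(1/\delta)\le C\mu^* .
\end{equation}

\begin{claim}\label{limit}
For $\Pi=1$, $\bar L_i$ and $\bar L_j\bar L_k$, the function $\Pi[\rho'(F)]$ tends to $0$ uniformly as $\delta\to0$.
\end{claim}

\begin{proof}
Only the last case needs proof. The function $h=\bar L_k[\rho'(F)]$ vanishes on $M$, and $\nabla h=o(\delta^{-1/2})$ by \eqref{word2}. So $h=o(\delta^{1/2})$. On $\Delta_0(Z)$, rescaled to unit size, the second derivatives of $h$ are $O(\delta^{1/2})$ by Lemma~\ref{interior}. By interpolation the first derivatives are $o(\delta^{1/2})$. This says in particular that $\delta^{1/2}\bar L_jh=o(\delta^{1/2})$.
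\end{proof}

The main estimate is the following.

\begin{claim}\label{quadratic}
Near $p$ we have $|\omega|\,\mu\le C(\mu^*)^2$.
\end{claim}

\begin{proof}
Write the given point as $Z_0=Z(\zeta_0)$, as in (4). Put $f(\zeta)=F(Z(\zeta))$, and let primes on $f$ denote $\partial_\zeta$. Then $\tau|f''|+\tau\asymp\mu+\delta$. The function $\tilde f=f-2i\tau f'$ satisfies
\[
\tilde f-f=O(\tau),\qquad \partial_\zeta\tilde f=-2i\tau f''=O(1).
\]
Let $\rho'(W,\chi)$ be an almost holomorphic extension of $\rho'$, and let $\Pi$ be one of the operators in Claim~\ref{limit}. With $\Pi$ acting on $Z$, set
\[
\Phi(Z,W)=\Pi\big[\rho'(W,\overline{F(Z)})\big],\qquad \Xi(\zeta)=\Phi(Z(\zeta),\tilde f(\zeta)),\qquad \Gamma(\zeta)=(\Pi\theta)(Z(\zeta)).
\]
Since $F$ is holomorphic, $\Phi(Z,F(Z))=\Pi[\rho'(F)]$ and $\Phi_W(Z,F(Z))=\Pi\theta$. The $W$-derivatives of $\Phi$ are $O(\log(1/\delta))$. So $\Xi\to0$ uniformly as $\tau\to0$.

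The function $\Phi$ depends on $Z$ only through $\bar F$, $\overline{L_iF}$ and $\overline{L_jL_kF}$. The $\zeta$-derivatives of these are $O(\tau^\infty)$, by our choice of the extensions $\ell_j$. The terms involving $\bar\partial\rho'$ are $O(\tau^\infty)$ as well. Hence
\begin{equation}\label{dXi}
\partial_\zeta\Xi=\Gamma\,\partial_\zeta\tilde f+O(\tau\log(1/\tau)).
\end{equation}

Let $\psi$ be a fixed cutoff function equal to $1$ on a neighborhood of the points $\zeta_0$ under consideration. Put $\mathsf k(\zeta)=\psi(\zeta)(\bar\zeta-\zeta_0)^{-3}$, so that $\partial_\zeta\mathsf k$ is bounded on $\tau>0$. Stokes' theorem on $\tau>0$ and the Cauchy--Green formula for $f''$ give
\[
\iint\mathsf k\,\partial_\zeta\Xi\,dA=O(1),\qquad
\iint\mathsf k\,\partial_\zeta\tilde f\,dA=c_1f''(\zeta_0)+O(1),
\]
with a constant $c_1\ne0$. Multiply the second identity by $\Gamma(\zeta_0)$, subtract the first, and use \eqref{dXi}. We obtain
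\begin{equation}\label{key}
\tau_0|\Gamma(\zeta_0)f''(\zeta_0)|\le C\tau_0^{1/2}+C\iint_{\operatorname{supp}\psi}\frac{\tau_0\,|\Gamma(\zeta)-\Gamma(\zeta_0)|\;\tau|f''(\zeta)|}{|\bar\zeta-\zeta_0|^3}\,dA .
\end{equation}

If $\Gamma$ is one of the $1/2$-H\"older rows \eqref{rows}, the right side is $O(\tau_0^{1/2})$. Therefore
\[
\tau_0f''(\zeta_0)=bV(Z_0)+O(\tau_0^{1/2})\qquad\text{for some }b\in\C .
\]
If $\Gamma=\bar L_j\bar L_k\theta$, then (4) and \eqref{grad} give
\[
|\Gamma(\zeta)-\Gamma(\zeta_0)|\le C\mu^*(Z_0)E^{1/8}\log E,\qquad \tau|f''(\zeta)|\le C\mu^*(Z_0)E^{1/8}.
\]
The integral of $\tau_0E^{1/2}|\bar\zeta-\zeta_0|^{-3}$ over the half-plane is finite, and by scaling it is independent of $\zeta_0$. So \eqref{key} yields
\[
|b|\,|\omega(Z_0)|\le C\mu^*(Z_0)^2+C\tau_0^{1/2}\log(1/\tau_0).
\]
Since $\mu(Z_0)\le C|b|+C\tau_0^{1/2}$, $\omega=O(\log(1/\delta))$ and $\mu^*\ge\delta^{1/8}$, the claim follows.
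\end{proof}

It remains to rule out that zeros of $\omega$ accumulate everywhere on $M$.

\begin{claim}\label{decay}
If $Z$ is close enough to $p$ and $|\omega(Z)|\ge2c_0$, then $\mu^*(Z)\le C\delta(Z)^{\sigma/2}$.
\end{claim}

\begin{proof}
Let $\eta>0$ be small, and let $\Omega_0$ be the intersection of $\Omega$ with a ball about $p$ on which $\mu^*\le\eta$. Put
\[
\mathcal S=\{Z\in\Omega_0:|\omega(Z)|\le c_0\},\qquad D(Z)=\dist(Z,\mathcal S)\in[0,\infty].
\]
If $\eta$ is small enough, Claim~\ref{quadratic} gives $\mu\le\mu^*/2$ on $\Omega_0\setminus\mathcal S$.

We estimate the supremum defining $\mu^*(Z)$, for $Z$ near $p$. Points of $\Omega_0\setminus\mathcal S$ contribute at most $\mu^*(Z)/2$. Points of $\mathcal S$ contribute at most $\eta e^{-\sigma D(Z)}$. By (1), points outside $\Omega_0$ are at distance at least $\frac12\log(1/\delta(Z))$. Hence
\begin{equation}\label{max}
\mu^*(Z)\le\max\big\{C\delta(Z)^{\sigma/2},\ \eta e^{-\sigma D(Z)}\big\}.
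\end{equation}

Suppose that $D(Z)\le\frac12\log(1/\delta(Z))$. Join $Z$ to $\mathcal S$ by a path of length at most $D(Z)+1$. By (1), the path stays near $p$ and within $\{\delta\le3\delta(Z)^{1/2}\}$. At arclength $l$ we have $D\ge D(Z)-l$. Integrating \eqref{grad} along the path and using \eqref{max}, we get
\[
|\omega(Z)|\le c_0+C\eta/\sigma+C\delta(Z)^{\sigma/4}\log(1/\delta(Z)).
\]
This is less than $2c_0$ if $\eta$ was chosen small and $Z$ is close to $p$. So $|\omega(Z)|\ge2c_0$ forces $D(Z)>\frac12\log(1/\delta(Z))$, and \eqref{max} proves the claim.
\end{proof}

We now finish Case II. Fix a large $\nu$, and let $\mathcal T$ be the set of points $Z-ite_n\in\Omega$ with $Z\in\Delta_0(Z_\nu)$ and $t\ge0$. Each of them is reached from $Z_\nu$ by a segment in $\Delta_0(Z_\nu)$, of bounded length, followed by a vertical descent. As long as $|\omega|\ge2c_0$ on such a path, Claim~\ref{decay} and \eqref{grad} bound the variation of $\omega$ by $C\delta(Z_\nu)^{\sigma/2}<c_0$. Since $|\omega(Z_\nu)|\geq3c_0$, we conclude that
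\[
|\omega|\ge2c_0\quad\text{and}\quad\mu^*\le C\delta^{\sigma/2}\qquad\text{on }\mathcal T .
\]

The set $\mathcal T$ contains a one-sided neighborhood of a nonempty open set $U\subset M$. There \eqref{word2} gives $|\nabla^lL_jL_kF|\le C\delta^{\sigma/2-l}$ for $l\ge1$. So $L_jL_kF$ extends continuously to $U$, and the parametrization in (4) shows that it belongs to $\A$. By Claim~\ref{limit}, on $U$ we have
\[
\rho'_W(F)\cdot L_iF=0,\qquad \rho'_W(F)\cdot L_jL_kF+\rho'_{WW}(F)(L_jF,L_kF)=0 .
\]
If $\bar B\in\bar H'$ annihilates the first group of relations, then $B$ is a multiple of $V$. The derivative of the last relation along $\bar V$ is $\bar\omega\neq0$. By Proposition~\ref{reflect}, $F$ is smooth on $U$.

In the real-analytic category, $L_jL_kF$ is now a combination of smooth CR functions with real-analytic coefficients. It thus belongs to the real-analytic class $\A$, and the same relations show that $F$ is real-analytic on $U$. This proves Proposition~\ref{nondeg}.\qed

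\section{Proof of Theorem \ref{T2}}

The hypotheses pass to open subsets of $M$. So it suffices to find one nonempty open set on which $F$ is regular, and we may shrink $M$ freely. We may assume that $M$ is finitely nondegenerate and that $\mathcal L$ has constant rank $r$. Then $r\ge1$. If $\mathcal L$ is indefinite at some point, Lewy's theorem finishes the proof, so assume that it is semidefinite. By Lemma~\ref{nofield} we may assume that $\partial F$ is injective. We are now in the setting of Section 5, and by Lemma~\ref{image} it is also enough to find a regular open piece of $X$.

If $P^\perp=P_0$ at some point, Lemma~\ref{transverse}(a) applies. Otherwise, since $P$ is a hyperplane, at every point we have
\[
P^\perp=P_0\oplus\C V,\qquad H'=P\oplus\C V
\]
for some vector $V$. The kernel of $\mathcal L'$ is then $P^\perp$ if $\mathcal L'(V,\bar V)=0$, and $P_0$ if not. Accordingly $\mathcal L'$ has rank $r$ or $r+1$. After shrinking, the rank is constant along $X$.

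\medskip\noindent\textbf{Case I: $\mathcal L'$ has rank $r$ along $X$.}
Suppose first that some regular function on $M'$ vanishes on $X$ without being flat at every point of $X$. Passing to a suitable derivative, we find a real regular function $\phi$ with $\phi|_X=0$ and $d\phi\neq0$ at some point of $X$. There $d\phi$ annihilates $\bar P$. It does not annihilate $\bar H'$, because $TX+\re H'=TM'$. So Lemma~\ref{transverse}(b) applies with $R=\phi$.

We may therefore assume that every regular function vanishing on $X$ is flat along $X$. This applies to the minors of order $r+1$ of $\mathcal L'$. It also shows that $X$ is not contained in the zero set of a nonzero real-analytic function on $M'$, when $M'$ is real-analytic. Hence, under (i) as well as under (ii), $M'$ is finitely nondegenerate at some point of $X$. Proposition~\ref{equal} applies.

\medskip\noindent\textbf{Case II: $\mathcal L'$ has rank $r+1$ along $X$, and $\kappa=0$.}
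Both hypersurfaces are Levi-nondegenerate near the points considered, and Proposition~\ref{nondeg} applies.

\medskip\noindent\textbf{Case III: $\mathcal L'$ has rank $r+1$ along $X$, and $\kappa\ge1$.}
Choose a regular rank $r+1$ subbundle of $H'$ on which $\mathcal L'$ is nondegenerate. Its Levi-orthogonal complement is regular and equals $P_0$ along $X$. Let $Y$ be a regular section of this complement such that $W^\#(Y)$ is a nonzero constant. We study the derivatives $\bar BY$, as in \cite{GL}. Along $X$,
\begin{equation}\label{BY}
\bar BY\in H'\cap\ker W^\#\quad\text{for }B\in H',\qquad\qquad \bar BY\in P\quad\text{for }B\in P .
\end{equation}
The first statement follows from $\rho'_W\cdot\bar BY=-\mathcal L'(Y,\bar B)=0$. For the second, the maximal minors of $\partial F$ form a continuous CR covector $\mathbf n$ with kernel $\partial F(\C^n)$. Differentiating $\mathbf n\cdot Y(F)=0$ gives $\mathbf n\cdot\bar L_j(Y\circ F)=0$, as required.

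The map $Y\circ F$ is not CR. Otherwise $(\partial F)^{-1}(Y\circ F)$ would be a nonzero section of $H$ with continuous CR components, contrary to Lemma~\ref{nofield}. After shrinking, there is thus a regular section $B$ of $H'$ such that $A=\bar BY$ has no zeros on $X$. Fix a constant vector $\mathbf e\notin H'$.

Suppose that $A\in P$ along $X$. Since $W^\#(A)=0$, we have $A\notin P_0$. As $\mathcal L'$ is semidefinite on $P$ with kernel $P_0$, it follows that $\mathcal L'(A,\bar A)\ne0$. Projecting $A$ into $H'$ along $\mathbf e$ does not change it on $X$, and Lemma~\ref{tangent} applies.

Suppose finally that $A\notin P$ at some point of $X$. Consider the relation
\[
R(W,v)=\det\big(Y(W),v_1,\dots,v_{n-1},\mathbf e\big).
\]
We have $R(F,\Lambda)=0$ because $Y\in P$ along $X$. By \eqref{BY}, at that point $R$ is annihilated by $\bar P$ but not by $\bar B$. So Lemma~\ref{transverse}(b) applies. This completes the proof of Theorem~\ref{T2}.\qed

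\begin{proof}[Proof of Corollary~\ref{C}]
By the Hopf lemma applied to $|F|^2-1$, the boundary map is CR-transversal. By Theorem~\ref{T2}, $F$ extends holomorphically across some point of the sphere. A proper holomorphic map between balls with this property is rational \cite{Fo}, and hence holomorphic near the closed ball \cite{CS2}. The classification of such maps is due to Webster \cite{W2} for $n\geq3$ and to Faran \cite{Fa} for $n=2$.
\end{proof}

\end{document}
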